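\documentclass[11pt,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb,hyperref}
\usepackage[margin=30mm]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{SQ}{Steiner's Question}

\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\step}[1]{\smallskip\textbf{\boldmath #1}}

\begin{document}

\title{Choosability and Almost Complete Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steiner (2022) constructed $K_t$-minor-free graphs that are not $(2-o(1))t$-choosable, and asked whether $2$ is the right constant. We prove that it is, apart from a polylogarithmic number of edges at each vertex of the minor. For every $\eps>0$ there is a constant $c$ such that, for large $t$, every graph that is not $(2+\eps)t$-choosable has a $t$-vertex minor of minimum degree at least $t-\log^c t$. The constant $2$ is best possible. It follows that $K_t$-minor-free graphs are $(4+o(1))t$-choosable.
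\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In 1943, Hadwiger \cite{Had} conjectured that $t-1$ colours suffice for every graph\footnote{Graphs are finite and simple, and logarithms are natural. We omit rounding where it does not matter.} with no $K_t$-minor. A graph is \emph{$k$-choosable} if it can be properly coloured whenever each vertex must take its colour from a prescribed list of at least $k$ colours. Wood and Linusson \cite{WL} showed, without Wagner's structure theorem, that $K_5$-minor-free graphs are $5$-choosable. They offered this as a step towards the List Hadwiger Conjecture, which says that $K_t$-minor-free graphs are $t$-choosable, and towards its weak form, with $O(t)$ in place of $t$.

The List Hadwiger Conjecture was disproved by Bar\'at, Joret and Wood \cite{BJW}. Steiner \cite{Steiner} raised the lower bound to $(2-o(1))t$, and asked the following.

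\begin{SQ}
Is every $K_t$-minor-free graph $2t$-choosable?
\end{SQ}

Much changed in 2026. Hadwiger's conjecture was disproved \cite{OAI1}. Norin and Steiner \cite{NS} proved that $O(t)$ colours suffice, and Norin \cite{Norin} that $3t$ do. The weak list conjecture was proved in \cite{OAI2}; see also \cite{GX1}. The explicit constants for choosability in \cite{OPW} remain far from $2$: the first version gives $219$, and the later one does not go below $30$.

This paper finds the exact constant when the minor is allowed to miss very few edges.

\begin{theorem}\label{main}
For every $\eps>0$ there is a constant $c$ such that, for all large $t$, every graph that is not $(2+\eps)t$-choosable has a $t$-vertex minor of minimum degree at least $t-\log^c t$.
\end{theorem}

Steiner's construction shows that the constant $2$ is optimal, even if many more edges may be missing.

\begin{theorem}\label{lower}
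For every $\eps>0$ and all large $t$, some graph is not $(2-\eps)t$-choosable and has no $t$-vertex minor of minimum degree at least $t-t/\log t$.
\end{theorem}

Theorem~\ref{main} gives a bound for every excluded minor.

\begin{corollary}\label{cor}
For every $\eps>0$ there is a constant $c$ such that the following holds for all large $t$. Let $H$ be a $t$-vertex graph in which at most $u$ vertices have degree greater than $t/\log^c t$. Then every $H$-minor-free graph is $(2+\eps)(t+u)$-choosable.
\end{corollary}

In particular, $K_t$-minor-free graphs are $(4+o(1))t$-choosable. If $H$ has at most $t^2/\log^{c+1}t$ edges then we may take $u=o(t)$, and the bound matches a lower bound of Fischer and Steiner \cite{FS} for random $H$. We do not answer Steiner's Question itself. For $K_t$ with no edge missing, our results place the asymptotic constant between $2$ and $4$.

The factor $2$ in our proof comes from the theorem of Reed and Seymour \cite{RS} that $K_t$-minor-free graphs are fractionally $2t$-colourable. Three obstacles lie between that theorem and Theorem~\ref{main}:
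\begin{itemize}
\item A fractional colouring has to be rounded with no loss. We give a randomised version of the Reed--Seymour argument for small graphs. Its independent sets are unpredictable enough for the nibble method of R\"odl \cite{Rodl} and Kahn \cite{Kahn}. (Rounding a fractional colouring is also a step in \cite{NS}.)
\item A small part of the graph can lose almost $t$ colours to vertices coloured earlier, which suggests a bound of $3t$. We show that such vertices can be made into a clique of a minor. Each of them then does the work of one branch set at the price of one colour, rather than two.
\item The small parts have to be combined. We let every colour choose its own decomposition into small parts, and sweep gradually through the graph.
\end{itemize}
As in \cite{WL}, no structure theorem is used.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{main}}
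%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix $0<\eps<1/100$, let $t$ be large, and put $z:=\log t$. The exponent in any bound written $z^{O(1)}$ depends only on $\eps$. Let $x:=\lceil z^{c_0}\rceil$, where the constant $c_0$ is much larger than all these exponents; none of them depends on $c_0$. Put
\[
\beta:=z^4,\quad b:=\lceil 1/\eps\rceil,\quad p:=x^{-40},\quad
j_0:=\lceil\log_2(1/\eps)\rceil,\quad D:=x^{320+20j_0}.
\]
Let $\M$ be the class of graphs with no $t$-vertex minor of minimum degree at least $t-5D/\eps$. This class is minor-closed and excludes $K_t$. Since $D$ is polylogarithmic in $t$, it suffices to prove that every graph in $\M$ is $(2+60\eps)t$-choosable.

We use the following facts about a $K_t$-minor-free graph with $n$ vertices.
\begin{itemize}
\item[(F1)] Its average degree is at most $tz$ \cite{Kos,Tho}.
\item[(F2)] Deleting some $8t\sqrt n$ or fewer vertices leaves no component with more than $2n/3$ vertices \cite{Lin}.
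\item[(F3)] It has a random vertex partition such that vertices in the same part are at distance at most $z^2$ in the graph, and each ball of radius $2$ lies in one part with probability $1-O(1/z)$. This follows from the $O(\log t)$ padded decompositions of Conroy and Filtser \cite{CF}.
\end{itemize}

An $n$-vertex graph is a \emph{$\delta$-expander} if at least $\delta|S|$ edges leave each set $S$ of at most $n/2$ vertices. Repeatedly splitting a graph along cuts that violate this condition removes at most $\delta n\log_2 n$ edges, since each vertex is on the smaller side at most $\log_2n$ times. This remains true if vertices are deleted between the splits.

In a $\delta$-expander of maximum degree at most $\Delta$, the \emph{lazy walk} follows each incident edge with probability $1/(2\Delta)$, and otherwise stays put. The uniform distribution is stationary. After $O((\Delta/\delta)^2\log n)$ steps from any start, each vertex has probability between $1/(2n)$ and $2/n$ \cite{SJ}. We call this number of steps the \emph{mixing time}.

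Weights are always non-negative, and $w(S):=\sum_{v\in S}w(v)$.

\subsection{Pieces}

Our first aim is to cut a graph in $\M$ into small parts whose earlier neighbours behave like a clique. The following lemma is in the spirit of Krivelevich and Nenadov \cite{KN}.

\begin{lemma}\label{expander}
Let $G\in\M$ be a $\delta$-expander of maximum degree at most $\Delta$, where $t/z^{O(1)}\le\delta\le t\le\Delta\le tz^{O(1)}$. Then $n:=|V(G)|\le tz^{O(1)}$.
\end{lemma}

\begin{proof}
By (F2) and expansion, $\delta n=O(\Delta t\sqrt n)$. Thus $n\le t^2z^{O(1)}$. Suppose that $n/t$ exceeds a sufficiently large power of $z$. Let $r:=\lceil z\sqrt{\Delta n}/\delta\rceil$, so that $r\Delta\le n$. Let $\tau=z^{O(1)}$ bound the mixing time of every subgraph that is a $(\delta/2)$-expander.

Take $6t$ lazy walks in turn. Each starts uniformly, has $r\tau$ steps, and runs in the graph $G'$ left by deleting the earlier walks. Note that $|V(G')|\ge n/2$. Stop if some vertex of $G$ has more than $\delta/2$ deleted neighbours; until then, $G'$ is a $(\delta/2)$-expander. A walk deletes at most $t^{1/2+o(1)}$ neighbours of a given vertex, and $O(r\tau\Delta/n)=o(\delta/t)$ in conditional expectation. By Chernoff's bound, with high probability we never stop.

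Let $u_1,\dots,u_r$ be the positions of a walk at times $\tau,2\tau,\dots,r\tau$. Let $f(v)$ be the number of $i$ with $u_iv\in E(G)$. Then $\EE\sum_vf(v)^2\le r\Delta+4r^2\Delta^2/n\le5r\Delta$. Call the walk \emph{wide} if this sum is at most $10r\Delta$. With high probability at least $t$ walks are wide.

At every later time, $\sum_{v\in V(G')}f(v)\ge r\delta/2$. By Cauchy--Schwarz, a wide walk has at least $r\delta^2/(40\Delta)$ neighbours in $G'$. A later walk misses them all with probability at most $(1-r\delta^2/(80\Delta n))^r\le e^{-z^2/80}$. So with high probability the wide walks form a $K_t$-minor, a contradiction.
\end{proof}

A \emph{scheme} in $G$ is a family of disjoint connected sets, called \emph{members}, with the following property. If two members are joined by a path with at most $z^2$ internal vertices, none in any member, then they are adjacent. The scheme \emph{serves} a vertex $v$ \emph{for} a set $S$ if $v$ lies in no member and is adjacent to at least $|N(v)\cap S|-\eps t$ members. Note that $v$ is then served for every subset of $S$.

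The next lemma is a version of a lemma of Gu and Xu \cite[Lemma~3.2]{GX2}. Merging through common neighbours goes back to Norin and Postle \cite{NP}.

\begin{lemma}\label{scheme}
Let $G\in\M$, $S\subseteq V(G)$ and $w\colon V(G)\to[0,1]$, with $w(V(G))\ge z^3|S|$. Then there is a scheme such that the vertices not served for $S$ have weight at most $\eps w(V(G))$.
\end{lemma}

\begin{proof}
At each $v\notin S$, mark $\min\{|N(v)\cap S|,2t\}$ edges to $S$. Start with the singletons of $S$ as members. A vertex outside all members \emph{sees} those to which it has a marked edge.

While some two members are both seen by at least one and at most $tz^2$ vertices, merge them through one such vertex. There are at most $|S|$ merges. So the number of members seen drops by more than $\eps t$ at no more than $z^2|S|/\eps$ vertices. Discard these vertices from consideration.

Next, each vertex outside the members independently joins at most one member, choosing each one that it sees with probability $\eps/(8t)$. Two members seen by a common vertex are seen by more than $tz^2$ vertices. So they remain non-adjacent with probability at most $e^{-\eps z^2/8}$. Discard the vertices that join a member or see two non-adjacent members. For some outcome their weight is at most $\eps w(V(G))/2$.

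Finally, while a path violates the definition of a scheme, merge its two members along it. Let $v$ be an undiscarded vertex outside the members. The members seen by $v$ were pairwise adjacent, so this stage merges no two of them, and there are fewer than $t$ of them. Hence all edges from $v$ to $S$ were marked, and $v$ is served. The unserved weight is at most $\eps w(V(G))/2+(2+z^2/\eps+z^2)|S|\le\eps w(V(G))$.
\end{proof}

We now assign levels by repeatedly raising vertices that cause trouble. A process of this kind, with different rules, is used in \cite{GX2}.

\begin{lemma}\label{levels}
The vertices of each $G\in\M$ have levels $\ell(v)\in\{0,1,\dots\}$ such that, with $V_j:=\{v:\ell(v)\ge j\}$:
\begin{itemize}
\item[(a)] for all $i\ge0$, each vertex $v$ has fewer than $t\beta^{2i+2}$ neighbours in $V_{\ell(v)-i}$;
\item[(b)] for all $j\ge0$ and all weights $w$ vanishing on $V_{j+1}$, there is a scheme such that the vertices not served for $V_{j+2}$ have weight at most $\eps w(V(G))$.
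\end{itemize}
\end{lemma}

\begin{proof}
Start with all levels $0$, and with functions $w_j=0$ for $j\ge0$. Repeat the following. If some $v$ violates (a), or has $w_j(v)=1$ for some $j\ge\ell(v)$, then raise its level by one. Otherwise, if (b) fails for $j$ and $w$, add to $w_j$ the largest multiple of $w$ that keeps $w_j\le1$. The second operation is always followed by the first, so it suffices to bound the levels.

Each $w_j$ is a sum of weightings that violated (b) for subsets of the current $V_{j+2}$. By Lemma~\ref{scheme}, $w_j(V(G))\le z^3|V_{j+2}|$.

Let $n:=|V(G)|$. We claim that $|V_j|\le n\beta^{-j}$ always holds. Suppose that this first fails for $V_{j+1}$. Each $v\in V_{j+1}$ has $w_{j'}(v)=1$ for some $j'\ge j$, or has $t\beta^{2i+2}$ neighbours in $V_{j-i}$ for some $i\ge0$. By (F1),
\[
|V_{j+1}|\le\sum_{j'\ge j}z^3n\beta^{-j'-2}+\sum_{i\ge0}\frac{zn\beta^{i-j}}{\beta^{2i+2}}<n\beta^{-j-1},
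\]
a contradiction.
\end{proof}

Fix $G\in\M$ and such levels.

\begin{definition}
A \emph{piece} is a set $X$ of at most $tz^{O(1)}$ vertices, together with a minor of $G$ that consists of $G[X]$, a disjoint clique $A$, and edges between them. For $v\in X$, let $d_X(v)$ be the number of neighbours of $v$ in $A$. A \emph{layout} of $K\subseteq V(G)$ is a sequence of disjoint pieces in $K$, each spanning at most $b$ consecutive levels, in which some vertices are declared \emph{good}. For each good vertex $v$ of a piece $X$ we require that:
\begin{itemize}
\item all vertices in earlier pieces have level at least $\ell(v)-b$;
\item at most $d_X(v)+3\eps t$ neighbours of $v$ lie in earlier pieces or have level greater than $\ell(v)+b$.
\end{itemize}
\end{definition}

\begin{lemma}\label{layout}
Let $K\subseteq V(G)$ with $|K|\le\exp(z^{O(1)})$. Then there is a random layout of $K$, taking at most $|K|+1$ values, in which each vertex of $K$ is good with probability exactly $1-6\eps$.
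\end{lemma}

\begin{proof}
We may always declare fewer vertices good. So by the minimax theorem and Carath\'eodory's theorem, it suffices to find, for positive weights $w$ on $K$, a layout whose good vertices have weight at least $(1-6\eps)w(K)$. We discard vertices six times, losing at most $\eps w(K)$ each time.

Discard the levels in the lightest residue class modulo $b$. The other levels form blocks of $b-1$ consecutive levels, which we order from highest to lowest. Consider a block with top level $j$. Apply Lemma~\ref{levels}(b) to the weights on this block, and discard its unserved vertices. The block induces a graph of maximum degree at most $\Delta:=t\beta^{2b+2}$.

Let $\kappa:=\Delta/(\eps^2t)$. Discard each $v$ with at least $\eps t$ neighbours in the block of weight greater than $\kappa w(v)$. By double counting, this loses at most an $\eps$-fraction of the weight. Divide the block into \emph{bands} by cutting the values of $\log_\kappa w$ at randomly shifted multiples of $b$. Discard $v$ if a cut falls between $w(v)$ and $\kappa w(v)$, which has probability $1/b$. Put heavier bands first. Each remaining vertex has fewer than $\eps t$ neighbours in earlier bands of the block. Weights in a band differ by a factor of at most $\kappa^b=z^{O(1)}$.

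Split each band into $\delta$-expanders, and discard the vertices incident to more than $\eps t$ cut edges. For a suitable $\delta=t/z^{O(1)}$ these form at most an $\eps\kappa^{-b}$-fraction of the band, and so carry at most an $\eps$-fraction of its weight. By Lemma~\ref{expander}, each expander has at most $tz^{O(1)}$ vertices.

In what remains of an expander, repeatedly grow a ball $X$ about a vertex until its set of outside neighbours has weight at most $\eps w(X)$. Remove $X$, and discard those neighbours. The radius of $X$ is $O(z/\eps)$. So the members of the scheme adjacent to $X$ are pairwise adjacent, and contracting them makes $X$ a piece.

Declare every $v\in X$ good. Its neighbours in earlier blocks or of level greater than $\ell(v)+b$ lie in $V_{j+2}$, so there are at most $d_X(v)+\eps t$ of them. It has at most $2\eps t$ other neighbours in earlier pieces.
\end{proof}

Let $N:=\lceil\beta^3\rceil$. Let $Q$ be the spanning subgraph of $G$ formed by the edges whose ends differ in level by at most $N$. By Lemma~\ref{levels}(a), $Q$ has maximum degree at most $\exp(z^{O(1)})$. A vertex $v$ is \emph{interior} in a partition of $V(G)$ if $N_Q[v]$ lies in one part. The next proof uses the rounding method of Kleinberg and Tardos \cite{KT}.

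\begin{lemma}\label{cover}
For every $m\ge x$ there are $m$ partitions of $V(G)$ such that vertices in the same part are at distance at most $z^2$ in $Q$, and each vertex is interior in at least $(1-\eps)m$ of them.
\end{lemma}

\begin{proof}
Apply (F3) to $Q$. The \emph{core} of a part is its set of interior vertices. Give each possible non-empty core an independent exponential clock, whose rate is the probability that this core occurs. Assign each vertex to the first core that contains it, or to a singleton part if there is none.

In any partition, $N_Q[v]$ meets at most one core. So the cores meeting $N_Q[v]$ have total rate at most $1$, while those containing it have total rate $1-o(1)$. Hence $v$ is interior in the new partition with probability $1-o(1)$.

Take $m$ independent copies. The conclusion fails at $v$ with probability $e^{-\Omega(\eps m)}$. This event is independent of the corresponding events at distance more than $z^2+2$. The Local Lemma finishes the proof.
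\end{proof}

\subsection{Samplers}

We need random independent sets that survive the gradual removal of vertices.

\begin{definition}
A \emph{sampler} on $X\subseteq V(G)$ of \emph{length} $T$ is a random sequence $\gamma=(v_1,\dots,v_T)$ of blanks and distinct vertices of $X$, together with a random independent set $I$ of vertices of $\gamma$, its \emph{output}. It has \emph{spread} at most $\eta$ if $\PP(v_i=v\mid v_1,\dots,v_{i-1})\le\eta$ for all $i$ and all $v\in X$. It is \emph{standard} if $T\le x^7$, its spread is at most $x^{-250}$, and $\PP(v\in\gamma)\le x^9/t$ for all $v$.
\end{definition}

The samplers of given length and spread form a compact convex set. To \emph{give up} means to fill the rest of $\gamma$ with blanks and output $\emptyset$. For distinct $u,v$, considering which comes first shows that a standard sampler satisfies
\begin{equation}\label{codeg}
\PP(u,v\in\gamma)\le2x^{-234}/t .
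\end{equation}

A \emph{bite} of a set $X$ with $|X|\le t^2$ is the union $W$ of mutually independent random sets $J_i\subseteq X$ such that, for all distinct $u,v\in X$,
\[
p_u:=\sum_i\PP(u\in J_i)\le p,\qquad \sum_i\PP(u,v\in J_i)\le p^2,\qquad \sum_i\PP(|J_i|>x^{20})\le e^{-x}.
\]
Put $M_S:=\prod_{u\in S}\mathbf 1[u\notin W]/(1-p_u)$ and $\xi:=x^{15}p^2$. A \emph{test} assigns weights $y_S$ to the sets $S\subseteq X$ of size at most $x^7$, such that $\sum_Sy_S\le1$ and $\sum_{S\ni u}y_S\le x^{-240}$ for all $u$.

\begin{lemma}\label{bite}
Each of the following holds for a bite with probability at least $1-2e^{-x}$.
\begin{itemize}
\item[(a)] Each of $\exp(x^9)$ given tests satisfies $|\sum_Sy_SM_S-\sum_Sy_S|\le\xi$.
\item[(b)] A given standard sampler on $X$ can be replaced by a sampler on $X\setminus W$ of the same length. Its spread grows by a factor of at most $1/(1-p)$. For $v\notin W$, both $\PP(v\in\gamma)$ and $\PP(v\in I)$ are divided by $1-p_v$, up to an additive error of $x^{32}p^2/t$.
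\end{itemize}
\end{lemma}

\begin{proof}
(a) Replace each $J_i$ of size greater than $x^{20}$ by $\emptyset$. This changes the outcome with probability at most $e^{-x}$. The Bonferroni inequalities give $\PP(S\cap W=\emptyset)=1-\sum_{u\in S}p_u+O(x^{14}p^2)$. Thus $\EE M_S=1+O(x^{14}p^2)$.

Since $M_S\le2$, emptying $J_i$ changes $\sum_Sy_SM_S$ by at most
\[
Y_i:=2\sum_{u\in J_i}\sum_{S\ni u}y_S\le2x^{-220},
\]
and $\sum_i\EE Y_i\le2x^7p\le1$. So the martingale that exposes the $J_i$ has increments and total conditional variance at most $2x^{-220}$. By Freedman's inequality \cite{Freedman}, it deviates by $p^2$ with probability at most $2\exp(-x^{60}/8)$. Now take a union bound.

(b) We apply (a) to two kinds of test. For each prefix of $\gamma$, weight each singleton by the conditional probability that it comes next. For each $v$, weight $S$ by $t/x^9$ times the probability that $v\in\gamma$ and that $S$ is the set of other vertices of $\gamma$; do the same with $v\in I$. The latter weightings are tests by \eqref{codeg}.

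After each prefix, multiply the probability of drawing $u$ by $M_{\{u\}}/(1+\xi)$, and that of a blank by $1/(1+\xi)$. By the first tests, the new probabilities sum to between $1-2\xi$ and $1$. Give up with the remaining probability. A completed run with vertex set $S$ has its old probability times $M_S(1+\xi)^{-T}$, and we produce its output as before. After any prefix, the chance of giving up later is at most $2T\xi$. So the other tests give the required estimates, with error $O(T\xi x^9/t)$.
\end{proof}

Call a sampler \emph{fresh} if it has length at most $x^7$, spread at most $x^{-300}$, and $\PP(v\in\gamma)\le2x^8/t$ for all $v$. Suppose that a fresh sampler is updated by Lemma~\ref{bite}(b) through $O(p^{-1}\log z)$ bites. Let $\theta_v$ be the product of the factors $1-p_v$, so $\theta_v\ge z^{-O(1)}$. Then the sampler remains standard, and for each surviving vertex $v$,
\begin{equation}\label{update}
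\PP_{\mathrm{new}}(v\in I)\ge\frac{\PP_{\mathrm{old}}(v\in I)}{\theta_v}-\frac1{xt}.
\end{equation}

\subsection{Eggs}

The next lemma is a short substitute for the main step of Reed and Seymour \cite{RS}, from whom we also take the words egg and yolk. In a weighted graph, a \emph{pair} $(Y,I)$ consists of a non-empty connected set $Y$ and an independent set $I\subseteq Y$. Its \emph{gain} is $2w(I)-w(Y)$.

\begin{lemma}\label{gain}
Every connected weighted graph has a pair $(Y,I)$ of non-negative gain with the following property. For every non-empty vertex set $S$ disjoint from $Y$, there is a pair $(Y',I')$ of non-negative gain such that $Y'$ meets $S$ and $I'$ does not.
\end{lemma}

\begin{proof}
Choose $(Y,I)$ with maximum gain $g$, and then with $|Y|$ maximum. Let $P=(v_1,\dots,v_r)$ be a shortest path from a neighbour of $Y$ outside $Y$ to $S$, avoiding $Y$. Then $P$ is induced, only $v_1$ is adjacent to $Y$, and only $v_r$ is in $S$.

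Let $P_1$ and $P_2$ be the sets of vertices with odd and even index, and let $g':=w(P_1)-w(P_2)$. The pair $(Y\cup P,I\cup P_2)$ has gain $g-g'$, so $g'>0$. The pair $(P,P_1)$ has gain $g'$, so $g'\le g$. Thus both pairs have non-negative gain. Take the first if $r$ is odd, and the second if $r$ is even.
\end{proof}

Let $k_0:=2\lceil(1+3\eps)t\rceil$. The following lemma is the heart of the proof. It says that a vertex which may lose $d_X(v)$ colours can be sampled correspondingly more often.

\begin{lemma}\label{local}
Every piece $X$ has a fresh sampler such that, for all $v\in X$,
\[
\PP(v\in I)\ge\frac{1-7\eps}{k_0-d_X(v)}.
\]
\end{lemma}

\begin{proof}
We work in the minor on $X\cup A$, which is in $\M$. Write $d(v):=d_X(v)<t$ and $n:=|X|+t\le tz^{O(1)}$. Let $\rho_0:=0$ and $\rho_{j+1}:=(1+\rho_j)/2-3\eps$, so that $\rho_{j_0}\ge1-7\eps$. Let $s_j:=x^{300+20(j_0-j)}$.

We prove by induction on $j\le j_0$ that every piece has a fresh sampler of length $jx^6+1$ and spread at most $1/s_j$, with $\PP(v\in I)\ge\rho_j/(k_0-d(v))$. This is trivial for $j=0$. Assume it for $j$, and put $\rho:=\rho_j$, $s:=s_{j+1}$ and $T:=(j+1)x^6+1$.

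Steps 1--5 show that for every $w\colon X\to[0,1]$ there is a sampler of length $T$ and spread at most $1/s$ with
\begin{equation}\label{claim}
\EE\,w(I)\ge\Bigl(\frac{1+\rho}2-\eps\Bigr)\sum_{v\in X}\frac{w(v)}{k_0-d(v)}-o(1).
\end{equation}
The experiment below fails with probability less than $t^{-5}$. In that case we stop it and make the output empty, which does not affect the estimates.

\step{Step 1. Stars:}
Let $r(v):=(1-\eps)\rho/(k_0-d(v))\le1/t$. Split $A$ into $O(1/(\eps p))$ batches of size at most $\eps pt$, and treat them in turn. Before each batch, let $\theta_v$ be $1$ minus $r(v)$ times the number of neighbours of $v$ in earlier batches. Then $\theta_v\ge\eps$.

Each $a$ in the batch independently runs the current sampler, obtaining a sequence $\gamma_a$. It keeps a random subset $J_a$ of its neighbours in the output, so that each surviving neighbour $v$ is kept with probability exactly $r(v)/\theta_v$. This is possible by \eqref{update}. By \eqref{codeg} the sets $J_a$ form a bite, and the next value of $\theta_v$ is $\theta_v(1-p_v)$. Give each vertex of the bite to one $a$ that kept it, and update the sampler by Lemma~\ref{bite}(b).

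We obtain disjoint independent sets $I_a\subseteq N(a)\cap X$. A vertex $v$ lies in one of them with probability $r(v)d(v)-O(p/\eps)$.

\step{Step 2. Eggs:}
We build disjoint connected sets called \emph{eggs}, each with an independent \emph{yolk}. The initial eggs are the sets $\{a\}\cup I_a$, with yolks $I_a$. The unused vertices of $X$ are partitioned into \emph{cells}, and each cell has a \emph{register} of eggs. At first there is one cell, and every egg is on its register. An egg is \emph{tired} once it has been created or enlarged in $x$ moves. Let $\delta:=t/x$. While a cell $C$ remains, apply the first available operation below.
\begin{itemize}
\item If $C$ does not induce a $\delta$-expander, split it along a violating cut. Both new cells inherit the register.
\item If a registered egg has fewer than $|C|/x$ neighbours in $C$, strike it off the register of $C$.
\item Make a \emph{move}, as follows.
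\end{itemize}

Take a lazy walk in $C$ with $\Delta=n$, a uniform start, and $x^4$ positions. Let $R$ be its vertex set. The mixing time is at most $x^2z^{O(1)}$, so $R$ meets the neighbourhood of every registered egg, except with probability less than $t^{-10}$.

Apply Lemma~\ref{gain} to $G[R]$, obtaining $(Y,I)$. Suppose that more than $D$ untired registered eggs are non-adjacent to $Y$. Then choose one of them, $E$, uniformly at random, and take $(Y',I')$ for $S=N(E)\cap R$. Add $Y'$ to $E$, and $I'$ to its yolk. Otherwise make $Y$ a new egg with yolk $I$, and add it to the register. In both cases, remove the newly used vertices from $C$.

There are at most $n$ moves and at most $n$ eggs. At the end the yolks have total weight at least $\frac12(w(X)+\sum_aw(I_a))$.

At most $n/x\le\eps t$ eggs are tired. Suppose that a register contains $(1+\eps)t$ untired eggs. Each is non-adjacent to at most $D$ older ones. So at most $\eps t$ of them are non-adjacent to more than $4D/\eps$ of the others. Then $t$ of them form a minor excluded from $\M$. Hence every register has at most $(1+2\eps)t$ eggs.

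\step{Step 3. Classes:}
There are $k_0/2$ \emph{classes}. Put the initial eggs in distinct classes. When an egg is created, put it in a uniformly random class not represented on the register. There are at least $\eps t$ choices. Eggs that are ever on a common register have distinct classes. Step 2 does not depend on the classes. So, given its whole outcome, two eggs share a class with probability at most $1/(\eps t)$.

Empty the yolks in every class with more than $x$ eggs. By Markov's inequality this loses at most $n^2/(\eps tx)=o(t)$ vertices in expectation.

Now consider an edge $uv$ of $G[X]$ between different eggs of one class, where $u$ was used before $v$. Either $uv$ was cut when a cell was split, or the egg containing $u$ was struck off the register of a cell containing $v$ after $u$ was used. There are at most $\delta n\log_2n$ cut edges. The cells from which a given egg is struck off are disjoint, so the second case involves at most $n/x$ vertices $v$ for each egg. Delete every such $v$ from its yolk. This loses at most $(\delta n\log_2n+n^2/x)/(\eps t)=o(t)$ vertices in expectation. The union of the yolks in each class is now independent.

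\step{Step 4. The sampler:}
Each class records a sequence. This starts with $\gamma_a$ if the class contains the egg of $a$, and continues with the walk of every move that creates or enlarges an egg of the class. Replace repeated vertices by blanks, and pad or truncate to length $T$. No truncation occurs in a class with at most $x$ eggs, so the sequence contains all remaining yolk vertices of the class.

Let $\gamma$ be the sequence of a uniformly random class. For a prefix $h$, let $F(h)$ be the set of vertices that follow $h$ in $\gamma$ with conditional probability greater than $1/s$. Then $|F(h)|<s$. A class is \emph{spoiled} if some entry of its sequence lies in $F(h)$, where $h$ is the preceding prefix.

Our sampler follows $\gamma$, and gives up instead of drawing such an entry. If it does not give up, it outputs the union of the yolks of the class. Its spread is at most $1/s$.

\step{Step 5. Few classes are spoiled:}
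The function $F$ is fixed, and the experiment does not refer to it. Given the past, $\gamma_a$ has spread $O(1/s_j)$. So the sequences $\gamma_a$ spoil $O(tx^7s/s_j)=O(t/x^{13})$ classes in expectation.

Consider a move in a cell with more than one vertex, and hence more than $\delta$ vertices. At each position, any given vertex not yet visited by the walk has conditional probability at most $1/\delta$. So appending the walk would spoil a given class with probability at most $x^4s/\delta$. This bounds the risk for a new egg. An enlarged egg is chosen uniformly from more than $D$ of the at most $2t$ registered eggs. So the risk for it is at most $2tx^4s/(\delta D)$. Altogether these moves spoil $O(nx^5s/D)=O(n/x^{15})$ classes in expectation.

A move in a cell $\{v\}$ creates the egg $\{v\}$, and this happens at most once for each $v$. Throughout the experiment, each class has at most $Ts$ vertices in the sets $F(h)$ of its prefixes. So these moves spoil at most $2tTs/(\eps t)$ classes in expectation.

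A spoiled class loses at most $x^7$ yolk vertices, so the total expected loss is $o(t)$. Dividing by the number of classes,
\[
\EE\,w(I)\ge\sum_vw(v)\frac{1+r(v)d(v)}{k_0}-o(1).
\]
Since $d(v)\le k_0/2$,
\[
\frac{1+r(v)d(v)}{k_0}=\frac{1-\bigl(1-(1-\eps)\rho\bigr)d(v)/k_0}{k_0-d(v)}\ge\frac{1+(1-\eps)\rho}{2(k_0-d(v))}.
\]
This proves \eqref{claim}.

\step{Step 6. Duality:}
Let $w$ be arbitrary. Set aside the $\eps t$ heaviest vertices (or all of them, if there are fewer). The others have weight at most $w(X)/(\eps t)$. Draw and output each heavy vertex alone with probability $1/t$. Otherwise use the sampler from \eqref{claim} for the rescaled remaining weights. The error term becomes $o(w(X)/t)$, so
\[
\EE\,w(I)\ge(\rho_{j+1}+\eps/2)\sum_v\frac{w(v)}{k_0-d(v)}.
\]
The same applies to $X\setminus Z$ for every $Z\subseteq X$. By the minimax theorem there is a sampler $\sigma_Z$ on $X\setminus Z$, of length $T$ and spread at most $1/s$, with $\PP(v\in I)\ge(\rho_{j+1}+\eps/2)/(k_0-d(v))$ for all $v\in X\setminus Z$.

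It remains to bound $\PP(v\in\gamma)$. Average $t$ samplers $\sigma_Z$, chosen in turn. Each time, let $Z$ be the set of vertices $v$ for which the earlier samplers already contribute at least $x^8/t$ to $\PP(v\in\gamma)$. The final set $Z$ has at most $t/x$ vertices. Draw and output each of these alone with probability $1/t$, and otherwise use the average. This sampler is fresh, and completes the induction.
\end{proof}

\subsection{Colouring}

Theorem~\ref{main} follows from the next lemma.

\begin{lemma}
$G$ is $k$-choosable, where $k:=(2+60\eps)t$.
\end{lemma}

\begin{proof}
Let each vertex $v$ have a list $L(v)$ of $k\le3t$ colours. Put
\[
m:=\Bigl\lceil\frac{3\log\beta}{\eps pN}\Bigr\rceil,\qquad p':=(1-2\eps)p,\qquad q:=\frac p{1-6\eps}.
\]
Then $m\ge x$ and $mp=o(\beta^{-2})$. Take the $m$ partitions from Lemma~\ref{cover}, and call their parts \emph{clusters}. A cluster has at most $\exp(z^{O(1)})$ vertices. Fix a random layout of each cluster by Lemma~\ref{layout}. Fix a sampler, by Lemma~\ref{local}, for every piece of every layout that can occur.

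\step{Step 1. The schedule:}
We colour in phases, using the $m$ partitions cyclically, one in each phase. Each vertex is \emph{active} for $Nm$ consecutive phases. The highest level starts first, and each level starts $m$ phases after the one above. So adjacent vertices that are active together are adjacent in $Q$.

When $v$ becomes active, delete from $L(v)$ the colours of its coloured neighbours. A vertex that is uncoloured after its last active phase is \emph{late}. Late vertices are coloured at once, one by one, from their lists, and each colour so used is deleted from the lists of the neighbours. Let $U$ be the set of vertices that are uncoloured or late.

In each phase let $p_u:=p$ if $u$ is active and interior, and $p_u:=0$ otherwise. Let $\theta_u(\tau)$ be the product of $1-p_u$ over the phases before phase $\tau$. These numbers are fixed in advance, and are at least $z^{-O(1)}$. Let $\mu(i):=(1-p')^i$ and $\mu_*:=\mu(Nm)\ge z^{-O(1)}$.

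In any $i$ consecutive active phases, $u$ is interior at least $(1-\eps)i-m$ times. So $\theta_u$ is multiplied by at most $(1+o(1))e^{-\eps pi}\mu(i)$. In particular, its final value satisfies
\begin{equation}\label{final}
\theta_u(\infty)\le2\beta^{-3}\mu_*.
\end{equation}

\step{Step 2. The invariants:}
Let $Y_v$ be the set of $Q$-neighbours of $v$ of level at least $\ell(v)$. For each layout in which $v$ is good, the \emph{blockers} of $v$ are its $Q$-neighbours in earlier pieces. The sets $Y_v$ and the sets of blockers are \emph{watched}. A watched set has at most $t\beta^2$ vertices. Each watched set and each piece contains active vertices during only $O(Nm)=O(p^{-1}\log z)$ phases.

We maintain the following at the start of each phase $\tau$.
\begin{itemize}
\item[(i)] Each piece $X$ has a standard sampler on $X\cap U$ satisfying \eqref{update}, with $\theta_v=\theta_v(\tau)$.
\item[(ii)] For each watched set $Y$ and each time $\tau'\le\infty$,
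\[
\Bigl|\sum_{u\in Y\cap U}\frac{\theta_u(\tau')}{\theta_u(\tau)}-\sum_{u\in Y}\theta_u(\tau')\Bigr|\le\frac tx.
\]
\item[(iii)] In each earlier phase, each active vertex $v$ lost at most $p'|L(v)|+t^{2/3}$ colours, apart from those lost to late vertices.
\end{itemize}

\step{Step 3. Consequences:}
Let $v$ become active in phase $\tau_0$, and let $\tau=\tau_0+i$ with $i\le Nm$. By (ii) with $\tau'=\infty$ and by \eqref{final}, the number of late vertices in $Y_v$ is always $o(\mu_*t)$.

By (ii) with $\tau'=\tau=\tau_0$ and by \eqref{final}, at most $\sum_{u\in N(v)}(1-\theta_u(\tau_0))+o(t)$ neighbours of $v$ are coloured before $v$ becomes active. Let $F_v$ be the set of neighbours of level greater than $\ell(v)+b$. The neighbours outside $F_v$ contribute at most $t\beta^2bmp=o(t)$ to the sum. Hence, by (iii),
\begin{equation}\label{list}
|L(v)|\ge\mu(i)\Bigl(k-\sum_{u\in F_v}\bigl(1-\theta_u(\tau_0)\bigr)-o(t)\Bigr).
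\end{equation}
Since $v$ is good in some layout, $|F_v|\le(1+3\eps)t$. So lists never become empty, and late vertices can be coloured.

Now let $v$ be good in a piece $X$ of a layout, with set of blockers $B$. Each blocker becomes active at most $bm$ phases after $v$. Blockers that have ceased to be active are covered by \eqref{final}. So (ii) with $\tau'=\tau$ gives
\[
|B\cap U|\le\mu(i)\Bigl(\sum_{u\in B}\theta_u(\tau_0)+o(t)\Bigr).
\]
This sum and the sum in \eqref{list} total at most $|F_v\cup B|\le d_X(v)+3\eps t$. Since $p'\ge(1-8\eps)q$,
\[
p'|L(v)|-q|B\cap U|\ge q\mu(i)\bigl(k-d_X(v)-28\eps t\bigr).
\]
Also $\theta_v(\tau)\le(1+o(1))\mu(i)$. So if $v\in U$, then by (i) the sampler of $X$ satisfies
\begin{equation}\label{enough}
\PP(v\in I)\bigl(p'|L(v)|-q|B\cap U|\bigr)\ge q\,\frac{(1-8\eps)(k-d_X(v)-28\eps t)}{k_0-d_X(v)}\ge q.
\end{equation}

\step{Step 4. One phase:}
Do the following independently for each cluster $K$ of the current partition and each colour $\alpha$. Lists and $U$ are not changed until the end of the phase.

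Draw a layout $\Pi$ of $K$, and \emph{select} $\alpha$ with probability $p'$. If $\alpha$ is selected, run the samplers of the pieces of $\Pi$ independently and in order. Call $v$ \emph{eligible} if it is in $U$, active, interior, and good in $\Pi$. An eligible vertex $v$ is a \emph{candidate} if it is output, $\alpha\in L(v)$, and no blocker of $v$ has received $\alpha$ in this run. A candidate \emph{receives} $\alpha$ with a probability that depends only on $v$ and $\Pi$. Choose this probability so that
\[
\sum_\alpha\PP(v\text{ receives }\alpha\mid\text{the layout for }\alpha\text{ is }\Pi)=q.
\]

This choice is possible, by induction along $\Pi$. Indeed, the same sum is at most $q$ for each blocker in $U$, and $0$ for the other blockers. The sampler containing $v$ is independent of what happens in earlier pieces. So the corresponding sum for $v$ being a candidate is at least the left side of \eqref{enough}.

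Colour each vertex with a colour that it received, if there is one. Then delete from the list of each active vertex all colours selected by its cluster.

The colouring stays proper. A vertex that receives $\alpha$ is interior, so all its active neighbours lie in its cluster and lose $\alpha$. Two adjacent vertices cannot both receive $\alpha$, since they lie in the same piece or one is a blocker of the other.

\step{Step 5. Keeping the invariants:}
Let $X$ be any piece or watched set. Let $J_{K,\alpha}$ be the set of vertices of $X\cap K$ that receive $\alpha$. We check that these mutually independent sets form a bite of $X\cap U$.

For $u\in X\cap U$ we have $\sum\PP(u\in J_{K,\alpha})=p_u$, because $q(1-6\eps)=p$. Two vertices are either in one piece of the drawn layout, or are sampled independently. So by \eqref{codeg}, the sum for two vertices is at most $3tp(2x^{-234}/t+x^{18}/t^2)\le p^2$. Given the layout, $|J_{K,\alpha}|$ is bounded by a sum of independent terms, each at most $x^7$, with mean at most $x^{10}$. So it exceeds $x^{20}$ with probability at most $\exp(-x^{12})$, and at most $t^3$ of the sets can be non-empty.

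Apply Lemma~\ref{bite}(b) to each piece. For each watched set apply Lemma~\ref{bite}(a) to the $O(Nm)$ distinct tests $y_{\{u\}}=\theta_u(\tau')/(xt\,\theta_u(\tau))$. If these always succeed then (i) holds, and the error in (ii) is $O(Nm\,\xi xt)\le t/x$. By Chernoff's bound, (iii) fails at a given vertex in this phase with probability at most $e^{-x}$.

Thus each bad event has probability at most $2e^{-x}$. It depends only on the clusters within distance $z^2$ in $Q$ of one vertex. So it shares a cluster with at most $m^2\exp(z^{O(1)})\le e^{x/2}$ other bad events. By the Local Lemma, some outcome of the phase avoids them all. After the last phase, every vertex is coloured.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorem~\ref{lower} and Corollary~\ref{cor}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The following construction is Steiner's \cite{Steiner}. We only check that it also excludes almost complete minors.

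\begin{proof}[Proof of Theorem~\ref{lower}]
We may assume that $\eps$ is small, and prove the result with $5\eps$ in place of $\eps$. Let $A$ and $B$ be disjoint cliques of size $n:=(1-\eps)t$. Form $G_0$ by including each edge between them independently with probability $1-\eps$. With high probability each vertex has at most $2\eps n$ non-neighbours.

Among any $t$ disjoint non-empty sets in $G_0$, at least $2\eps t$ are singletons. Say $\eps t$ of these lie in $B$. At least $\eps t$ of the sets lie inside $A$, and at least half of those have size at most $2/\eps$. Each such set and each singleton in $B$ are non-adjacent with probability at least $\eps^{2/\eps}$, independently. There are only $t^{O(t)}$ choices for the sets. By Chernoff's bound we may fix $G_0$ so that every $t$-vertex minor misses $\Omega(t^2)$ edges.

Give the vertices of $A$ disjoint lists of size $2t$. For each colouring of $A$ from these lists, attach a new copy of $B$ to $A$ as in $G_0$. The list of a vertex in this copy consists of the colours of its neighbours in $A$, and $n-1$ further colours common to the copy. Every list has size at least $(2-5\eps)t$, and there is no colouring from these lists.

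A $t$-vertex graph of minimum degree at least $t-t/\log t$ is $(n+1)$-connected. Since $A$ is a clique, any such minor would be a minor of one copy of $G_0$. This is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We may assume that $\eps<1$ and $u\le t$. Let $G$ be a graph that is not $(2+\eps)(t+u)$-choosable. By Theorem~\ref{main}, $G$ has a minor $G'$ on $(1+\eps/4)(t+u)$ vertices, each with at most $d$ non-neighbours, where $d$ is polylogarithmic in $t$.

Among any $d^2+d+2$ vertices of $G'$, some two are adjacent and have no common non-neighbour. Choose $u$ disjoint such edges and contract them. This gives $u$ vertices adjacent to all others, which we use for the vertices of large degree in $H$.

At least $t-u+\eps t/4$ vertices remain. Sauer and Spencer \cite{SS} proved that two $n$-vertex graphs with maximum degrees $\Delta_1$ and $\Delta_2$ can be placed edge-disjointly on the same vertex set if $2\Delta_1\Delta_2<n$. For large $c$, this applies to the rest of $H$, padded with isolated vertices, and the complement of the rest of $G'$. Hence $H$ is a minor of $G$.
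\end{proof}

\begin{thebibliography}{99}

\bibitem{BJW} J.~Bar\'at, G.~Joret and D.~R. Wood. Disproof of the List Hadwiger Conjecture. \emph{Electron. J. Combin.} 18:P232, 2011.

\bibitem{CF} J.~Conroy and A.~Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. In \emph{Proc. 57th STOC}, 2025.

\bibitem{FS} O.~Fischer and R.~Steiner. On the choosability of $H$-minor-free graphs. \emph{Combin. Probab. Comput.} 33, 2024.

\bibitem{Freedman} D.~A. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3:100--118, 1975.

\bibitem{GX1} Y.~Gu and R.~Xu. A shorter proof of the linear list Hadwiger conjecture. arXiv:2610.01946, 2026.

\bibitem{GX2} Y.~Gu and R.~Xu. An asymptotically tight bound on the defect in the list version of Hadwiger's conjecture. arXiv:2612.39746, 2026.

\bibitem{Had} H.~Hadwiger. \"Uber eine Klassifikation der Streckenkomplexe. \emph{Vierteljschr. Naturforsch. Ges. Z\"urich} 88:133--142, 1943.

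\bibitem{Kahn} J.~Kahn. Asymptotically good list-colorings. \emph{J. Combin. Theory Ser. A} 73:1--59, 1996.

\bibitem{KT} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships. \emph{J. ACM} 49:616--639, 2002.

\bibitem{Kos} A.~V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. \emph{Combinatorica} 4:307--316, 1984.

\bibitem{KN} M.~Krivelevich and R.~Nenadov. Complete minors in graphs without sparse cuts. \emph{Int. Math. Res. Not.}, 2021.

\bibitem{Lin} X.~Lin. On separators in $K_h$-minor-free graphs. arXiv:2610.40270, 2026.

\bibitem{Norin} S.~Norin. Preprint, arXiv:2612.26943, 2026.

\bibitem{NP} S.~Norin and L.~Postle. Connectivity and choosability of graphs with no $K_t$ minor. \emph{J. Combin. Theory Ser. B} 158, 2023.

\bibitem{NS} S.~Norin and R.~Steiner. Preprint on the linear Hadwiger conjecture, 2026.

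\bibitem{OAI1} OpenAI. A counterexample to Hadwiger's conjecture. Preprint, 2026.

\bibitem{OAI2} OpenAI. A linear list-coloring bound in terms of the Hadwiger number. Preprint, 2026.

\bibitem{OPW} S.~Oum, L.~Postle and D.~R. Wood. Every $K_{t+1}$-minor-free graph is $30t$-colourable. arXiv:2612.07294, 2026. (First version by Postle and Wood.)

\bibitem{RS} B.~Reed and P.~Seymour. Fractional colouring and Hadwiger's conjecture. \emph{J. Combin. Theory Ser. B} 74:147--152, 1998.

\bibitem{Rodl} V.~R\"odl. On a packing and covering problem. \emph{European J. Combin.} 6:69--78, 1985.

\bibitem{SS} N.~Sauer and J.~Spencer. Edge disjoint placement of graphs. \emph{J. Combin. Theory Ser. B} 25:295--302, 1978.

\bibitem{SJ} A.~Sinclair and M.~Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. \emph{Inform. and Comput.} 82:93--133, 1989.

\bibitem{Steiner} R.~Steiner. Improved lower bound for the list chromatic number of graphs with no $K_t$ minor. \emph{Combin. Probab. Comput.} 31, 2022.

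\bibitem{Tho} A.~Thomason. An extremal function for contractions of graphs. \emph{Math. Proc. Cambridge Philos. Soc.} 95:261--265, 1984.

\bibitem{WL} D.~R. Wood and S.~Linusson. Thomassen's choosability argument revisited. \emph{SIAM J. Discrete Math.} 24, 2010.

\end{thebibliography}

\end{document}
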